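\documentclass[12pt,a4paper,reqno,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\m}{\mathfrak m}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Quantised delays in the complex Ginzburg--Landau equation]{Quantised logarithmic delays and front selection in the complex Ginzburg--Landau equation}
\author{Claude}
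\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the invasion of the unstable state in the cubic complex Ginzburg--Landau equation on the line. Formal asymptotics predict that steep initial data produce a front which trails the linear spreading ray by Bramson's delay $\frac{3}{2\lambda_\star}\ln t$. We determine the front position up to a bounded error for \emph{every} nonzero bounded continuous datum vanishing on a right half-line, and for all values of the two dispersion parameters. The delay is always $\frac{2\ell+3}{2\lambda_\star}\ln t$, where the integer $\ell\geq0$ is the index of the first nonzero term in a sequence of weighted moments. Every $\ell$ is attained by a smooth compactly supported datum, so the coefficient $\frac32$ is generic but not universal. When the nonlinear dispersion is at most $\sqrt3$ in modulus, all these solutions converge, in the delayed frame, to one and the same front, whose wake is the plane wave predicted by marginal stability. In particular, the selection conjectured for most complex step-like data in the Ginzburg--Landau equation with real coefficients holds for all of them. The proofs use no comparison principle. They rest on weighted moments, a Liouville-type theorem that needs information on the leading edge only, and a unique continuation argument at $t=\infty$ which shows that $\ell$ is finite.
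\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and presentation of main results}

A local disturbance of an unstable state grows, saturates and spreads. For the Fisher--KPP equation $u_t=u_{xx}+u-u^3$ with nonnegative localised data, the outcome hardly depends on the disturbance. The solution approaches the slowest positive travelling wave, and Bramson \cite{Br} located it at
\[
2t-\tfrac32\ln t+O(1).
\]
This law is expected to hold far beyond order-preserving equations \cite{EvS,SSES}. The standard test case is the complex Ginzburg--Landau equation
\begin{equation}\label{cgl}
u_t=(1+i\alpha)u_{xx}+u-(1+i\beta)|u|^2u,\qquad t>0,\ x\in\R,
\end{equation}
where $u$ is complex-valued and $\alpha,\beta\in\R$. Depending on the parameters, its fronts leave behind a plane wave or spatio-temporal chaos. The linear spreading speed and the associated decay rate are
\[
c_\star=2\sqrt{1+\alpha^2},\qquad \lambda_\star=\frac1{\sqrt{1+\alpha^2}}.
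\]

Without positivity, different parts of the initial disturbance can cancel in the leading edge, and it is not clear how far this can hold the front back. We answer this question for all step-like data.
\begin{itemize}
\item[$\to$] \textbf{Quantisation} (Theorem \ref{t:position}). For all $\alpha,\beta$, each nonzero step-like datum produces a front at $c_\star t-\frac{2\ell+3}{2\lambda_\star}\ln t+O(1)$ for some integer $\ell\ge0$.
\item[$\to$] \textbf{Realisation} (Theorem \ref{t:all}). Every $\ell$ occurs, even for real solutions of $u_t=u_{xx}+u-u^3$. The value $\ell=0$ is generic.
\item[$\to$] \textbf{Selection} (Theorem \ref{t:conv}). For $|\beta|\le\sqrt3$, the limiting profile and the wavenumber it selects depend neither on the datum nor on $\ell$.
\end{itemize}

\subsection{Relation to previous work}

Selection of speeds and patterns by marginal stability was proposed by Dee and Langer \cite{DL} and, for \eqref{cgl}, by Nozaki and Bekki \cite{NB}. Ebert and van Saarloos \cite{EvS} derived the coefficient $\frac32$ for general pulled fronts by matched asymptotics. Storm, Spruijt, Ebert and van Saarloos \cite{SSES} extended this formal derivation to fronts that emerge from steep data and generate periodic or chaotic states, and they predicted a logarithmic drift of the phase. The description of the nonlinearity as a localised sink in a heat equation, used throughout below, comes from their paper.

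For positive solutions of scalar equations, PDE proofs of Bramson's theorem based on the Dirichlet heat kernel are given in \cite{HNRR,NRR}. Other coefficients are known to arise from special nonlinearities \cite{BH,Gi}. Here the equation is fixed, and they arise from the datum.

Without a comparison principle, Collet and Eckmann \cite{CE} obtained upper bounds on the speed. Avery and Scheel \cite{AS1} and Avery \cite{Av} proved selection, with coefficient $\frac32$, for open sets of steep data close to a marginally stable front with an exponentially stable wake. The latter hypothesis fails for \eqref{cgl} because of the gauge symmetry. Selection of a \emph{pushed} pattern-forming front, again for nearby data, was proved recently for the FitzHugh--Nagumo system \cite{ACR,ACRS}. For \eqref{cgl} with $\alpha=\beta=0$, the critical front is stable under small localised complex perturbations \cite{BK,EW,AS2}, but these perturbations do not include step-like data. The survey \cite[Section 1.2]{AHS} records the conjecture that most complex step-like data select this front, up to a rotation. We know of no published result that locates the front of \eqref{cgl} for arbitrary step-like data.

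Our starting point is the work of Bouin, Lam and Wu \cite{BLW} on shifting environments and competition systems. They single out one front from a family by the limit of a moment against a corrector \cite[Theorem 1.3]{BLW}, and they identify limiting solutions by a Liouville theorem whose only quantitative hypothesis concerns the leading edge \cite[Theorem 1.8]{BLW}. We keep these two principles. Their barriers and sliding arguments are not available for \eqref{cgl}. Moreover their moment is always positive, whereas ours may vanish.

\subsection{Main results on the front position}

Let $\cS$ be the vector space of \emph{step-like} data, that is, of bounded continuous functions $u_0:\R\to\C$ that vanish on some right half-line. We pass to the leading-edge variables
\begin{equation}\label{var}
y=\lambda_\star(x-c_\star t),\qquad u(t,x)=e^{i\alpha t-(1-i\alpha)y}\,w(t,y),\qquad d=\frac1{1-i\alpha}.
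\end{equation}
Then $|u|=e^{-y}|w|$, and \eqref{cgl} becomes
\begin{equation}\label{weq}
w_t=d\,w_{yy}-S,\qquad S=(1+i\beta)e^{-2y}|w|^2w.
\end{equation}
This equation is invariant under $w\mapsto e^{i\varphi-b}w(t,y+b)$ for $\varphi,b\in\R$. Fractional powers of $d$ denote principal values.

Our correctors are the odd polynomial solutions of the adjoint equation $\m_t+d\,\m_{yy}=0$, defined by
\begin{equation}\label{mj}
e^{dt\xi^2}\sin(\xi y)=\sum_{j\ge0}\m_j(t,y)\,\xi\,(d\xi^2)^j,\qquad
\m_j(t,y)=\sum_{k=0}^j\frac{t^{j-k}}{(j-k)!}\,\frac{y^{2k+1}}{(-d)^k(2k+1)!}.
\end{equation}
Thus $\m_0=y$. Whenever the limit exists, we set
\[
\mu_j=\lim_{t\to\infty}\int_\R \m_j(t,y)\,w(t,y)\dd y.
\]
The front position at level $\kappa>0$ is $x_\kappa(t)=\sup\{x:|u(t,x)|\ge\kappa\}$.

\begin{theorem}\label{t:position}
Let $\alpha,\beta\in\R$ and $u_0\in\cS\setminus\{0\}$. There is an integer $\ell=\ell(u_0)\ge0$ such that $\mu_0,\dots,\mu_\ell$ exist, $\mu_j=0$ for $j<\ell$, and $\mu_\ell\ne0$. For every sufficiently small $\kappa>0$,
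\begin{equation}\label{pos}
x_\kappa(t)=c_\star t-\frac{2\ell+3}{2\lambda_\star}\ln t+O(1)\qquad\text{as }t\to\infty.
\end{equation}
More precisely, set
\[
A_\infty=\frac{\Gamma(\ell+\frac32)}{\pi d^{3/2}}\,\mu_\ell,\qquad b(t)=\ln|A_\infty|-\big(\ell+\tfrac32\big)\ln t,
\]
\[
X(t)=c_\star t+\frac{b(t)}{\lambda_\star},\qquad \Theta(t)=\alpha t+\alpha b(t)+\arg A_\infty .
\]
Then there is $C>0$ such that, for every $x\ge0$,
\begin{equation}\label{edge}
\limsup_{t\to\infty}\Big|e^{-i\Theta(t)}e^{(1-i\alpha)\lambda_\star x}\,u(t,X(t)+x)-\lambda_\star x\Big|\le C .
\end{equation}
\end{theorem}

The exponents have a simple interpretation. Since $u$ is bounded, $w$ is exponentially small behind the front, which therefore acts as a Dirichlet boundary. The $j$-th self-similar Dirichlet mode of the heat equation has slope of order $t^{-j-3/2}$ at the boundary, and $\mu_j$ is its coefficient. The front sits where $|w|\approx e^y$. The main difficulty is to show that some mode is present at all, since the boundary recedes faster when $w$ decays faster.

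\begin{theorem}\label{t:all}
Let $\alpha,\beta\in\R$.
\begin{itemize}
\item[(i)] For every integer $n\ge0$ there is $u_0\in C_c^\infty(\R)$ with $\ell(u_0)=n$. If $\alpha=\beta=0$, it can be chosen real-valued.
\item[(ii)] The set $\{\ell=0\}$ is open and dense in $\cS$ for the norm
\[
\|u_0\|=\|u_0\|_\infty+\|w_0\|_\infty+\int_\R(1+|y|)|w_0|\dd y,\qquad w_0=w(0,\cdot).
\]
\end{itemize}
\end{theorem}

The delay coefficients of compactly supported data thus form exactly the set $\{\frac32,\frac52,\frac72,\dots\}$.

\subsection{Rigidity and convergence to the critical front}

The following Liouville theorem is used in all the proofs.

\begin{theorem}\label{t:liouville}
Let $A\in\C$, and let $w$ solve \eqref{weq} in $(-\infty,0]\times\R$. Assume that $e^{-y}w$ is bounded, and that $w-Ay$ is bounded in $(-\infty,0]\times[0,\infty)$.
\begin{itemize}
\item[(i)] If $A=0$, then $w\equiv0$.
\item[(ii)] If $|\beta|\le\sqrt3$, there is at most one such solution for each $A$.
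\end{itemize}
\end{theorem}

\begin{theorem}\label{t:conv}
Let $\alpha\in\R$ and $|\beta|\le\sqrt3$. There is a unique bounded function $Q$ such that $e^{i\alpha t}Q(x-c_\star t)$ solves \eqref{cgl} and $e^{(1-i\alpha)\lambda_\star x}Q(x)=\lambda_\star x+O(1)$ as $x\to+\infty$. Its modulus is strictly decreasing and, as $x\to-\infty$,
\begin{equation}\label{wake}
|Q|^2\to1-q_\star^2,\qquad \frac{Q'}{Q}\to iq_\star,\qquad\text{where}\quad q_\star=\frac{\alpha+\beta}{\sqrt{1+\alpha^2}+\sqrt{1+\beta^2}} .
\end{equation}
For every $u_0\in\cS\setminus\{0\}$ and every $R>0$,
\begin{equation}\label{conv}
\lim_{t\to\infty}\ \sup_{x\ge-R}\big|u(t,X(t)+x)-e^{i\Theta(t)}Q(x)\big|=0 .
\end{equation}
\end{theorem}

For $\alpha=\beta=0$, the profile $Q$ is the critical Fisher--KPP wave and $\Theta$ is constant. This proves the conjecture recalled above, for all nonzero step-like data. We make no claim about the region far behind the front, where the plane wave may be unstable. For $|\beta|>\sqrt3$, Theorems \ref{t:position} and \ref{t:all} hold, but we do not assert convergence to a profile.

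The proof of Theorem \ref{t:position} goes as follows. We subtract the first terms of the expansion of the Dirichlet kernel in the correctors $\m_j$, and evaluate the solution at times when the front touches a suitable envelope. If the corresponding moments vanish, the recentred solutions converge to a nonzero ancient solution with $A=0$, which Theorem \ref{t:liouville} forbids. To exclude $\ell=\infty$, the number of subtracted terms must be allowed to grow like $t^{2/3}$, and the boundary must be tilted along the path of the front. This forces a decay so fast that a quasi-analyticity argument applies.

Subtracting Taylor polynomials from a fundamental solution and convexifying the weight are ideas from the theory of strong unique continuation \cite{JK,Es,KT}. Our touching times are versions of P\'olya peaks \cite{DS}. The identity in Lemma \ref{l:null}(i) is the analogue of a relation found for the Fisher--KPP equation by Berestycki, Brunet and Derrida \cite{BBD}.

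Section \ref{s:sink} introduces the sink and its moments, and Section \ref{s:kernel} contains the linear estimate. Theorems \ref{t:position} and \ref{t:all} are proved in Sections \ref{s:position} and \ref{s:all}. Section \ref{s:rigid} gives the proof of Theorem \ref{t:liouville}, which is independent of Sections \ref{s:kernel}--\ref{s:all}, and then that of Theorem \ref{t:conv}. Standard a priori bounds are collected in Appendix \ref{s:app}.

\section{Interlude: the sink and its moments}\label{s:sink}

We write $\langle y\rangle=1+|y|$ and $\hat f(\zeta)=\int e^{-i\zeta y}f(y)\dd y$. The heat kernel is $K(t,y)=(4\pi dt)^{-1/2}e^{-y^2/(4dt)}$, and the Dirichlet kernel is
\begin{equation}\label{G}
G(t,z,\sigma)=K(t,z-\sigma)-K(t,z+\sigma)=\frac2\pi\int_0^\infty\sin(\xi z)\sin(\xi\sigma)\,e^{-dt\xi^2}\dd\xi .
\end{equation}
Note that $\Re d>0$, $\Re(1/d)=1$ and $|d|\le1$. For all real $y,z,\sigma$,
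\begin{equation}\label{Gb}
\int_0^\infty|K_y(t,y)|\dd t\le C,\qquad \int_0^\infty|G(t,z,\sigma)|\dd t\le C|\sigma|,\qquad |G(t,z,\sigma)|\le\frac{C|z\sigma|}{t^{3/2}} .
\end{equation}
The first bound follows by scaling, the second by integrating the first between $z-\sigma$ and $z+\sigma$, and the third from the integral in \eqref{G}.

\begin{lemma}\label{l:apriori}
Let $u_0\in\cS\setminus\{0\}$. The solution is global, and $|u|\le M$ with $M$ depending only on $\alpha$, $\beta$ and a bound for $\|u_0\|_\infty$. Moreover,
\[
\|w(t)\|_2+\|w(t)\|_\infty\le C\big(\|w_0\|_2+\|w_0\|_\infty\big),\qquad \|e^{ay}w(t)\|_\infty\le C_ae^{C_at}\|e^{ay}w_0\|_\infty\quad(a\ge-1),
\]
where the constants depend on $u_0$ only through $M$. Finally, $u$ is real analytic in $(0,\infty)\times\R$, and $u(t,\cdot)\not\equiv0$ for all $t$.
\end{lemma}

This is proved in Appendix \ref{s:app}. We measure the position of the front by the continuous function $Y$ defined by
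\begin{equation}\label{Y}
e^{Y(t)/2}=\sup_{y\in\R}e^{-y/2}|w(t,y)| .
\end{equation}
It is bounded above, since $e^{-y}|w|^2=|u||w|$. From $|w|\le e^{(Y+y)/2}$ and $|u|^2\le\min(M^2,e^{Y-y})$ we obtain
\begin{equation}\label{Sb}
|S(t,y)|\le C\,\cE(Y(t),y),\qquad\text{where}\quad \cE(Y,y):=e^{Y}e^{-|y-Y|/2}.
\end{equation}
We shall often use that $\cE$ is increasing in $Y$.

It is convenient to absorb the initial datum into the source term.

\begin{definition}\label{d:adm}
Let $0\le s_0<s_1$ and $C_0>0$. A pair $(w,Y)$ is \emph{admissible} if the following hold.
\begin{itemize}
\item The function $w$ is bounded on $[s_0,\infty)\times\R$ and vanishes at time $s_0$, and $Y$ is bounded above.
\item With $\Sigma:=w_t-dw_{yy}$, one has $|w|\le C_0e^y$ and $|\Sigma(s,y)|\le C_0\,\cE(Y(s),y)$.
\item For $s\ge s_1$, the function $w$ solves \eqref{weq} and $Y$ is given by \eqref{Y}.
\end{itemize}
The \emph{exponent} of the pair is $\nu=\liminf_{s\to\infty}\big(-Y(s)/\ln s\big)\in[0,\infty]$.
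\end{definition}

Fix a smooth function $\chi$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. If $u_0\in\cS\setminus\{0\}$, then $|w|\le Ce^{-|y|}$ for $t\le1$, so $(\chi(t)w,Y)$ is admissible with $s_0=0$ and $s_1=1$. By a translation in time we may \emph{start the solution at any time $s_0\geq0$}. This changes neither $C_0$ nor $\nu$.

The set $\{\zeta:\Re(d\zeta^2)<0\}$ consists of two open sectors $\pm\cC$ of angle $\frac\pi2$, where $\cC$ lies in the upper half-plane. We call a polynomial $p(s,y)$ \emph{caloric} if $p_s+dp_{yy}=0$, and we count its degree with weight $2$ for $s$. The caloric polynomials of degree at most $n$ are spanned by $p_0,\dots,p_n$, where $e^{ds\zeta^2-i\zeta y}=\sum_k p_k(s,y)\zeta^k$. For an admissible pair, put
\[
F(\zeta)=\int_{s_0}^\infty\!\!\int_\R e^{ds\zeta^2-i\zeta y}\,\Sigma\dd y\dd s,\qquad \mu(p)=\int_{s_0}^\infty\!\!\int_\R p\,\Sigma\dd y\dd s .
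\]
When these integrals converge absolutely, Duhamel's formula gives
\[
F(\zeta)=\lim_{t\to\infty}e^{dt\zeta^2}\hat w(t,\zeta),\qquad \mu(p)=\lim_{t\to\infty}\int_\R p\,w\dd y .
\]

\begin{lemma}\label{l:null}
Let $(w,Y)$ be admissible.
\begin{itemize}
\item[(i)] $F$ is holomorphic on $\pm\cC\cap\{|\Im\zeta|<\frac14\}$, and vanishes on $-\cC\cap\{|\Im\zeta|<\frac14\}$.
\item[(ii)] Let $p$ be caloric of degree $n$. If $\lfloor n/2\rfloor<\nu-1$, then $\mu(p)$ converges absolutely. If $n<2\nu-2$, then $\mu(p)=0$.
\end{itemize}
\end{lemma}

\begin{proof}[{\bf Proof of Lemma \ref{l:null}}]
For $|\Im\zeta|\le\frac14$ we have
\begin{equation}\label{Sighat}
\int_\R|e^{-i\zeta y}\Sigma(s,y)|\dd y\le Ce^{(1+\Im\zeta)Y(s)},
\end{equation}
which is bounded in $s$. This gives holomorphy. If moreover $\Im\zeta<0$, then $\hat w(t,\zeta)$ is bounded in $t$, because $|w|\le C\min(1,e^y)$. This proves (i).

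The first claim of (ii) follows from $|p|\le C(1+s)^{\lfloor n/2\rfloor}\langle y\rangle^n$. For the second, choose $a$ with $\frac n2<a<\min(\nu-1,\frac{n+1}2)$, and let $\zeta=-i\tau/\sqrt d\in-\cC$ with $\tau>0$. For each $\epsilon>0$ and all small $\tau$,
\[
\Big|e^{-s\tau^2-i\zeta y}-\sum_{k\le n}p_k(s,y)\zeta^k\Big|\le C_\epsilon\big((1+s)\tau^2\big)^{a}e^{\epsilon|y|}.
\]
Indeed, one uses Taylor's formula when $(1+s)\tau^2\le1$, and bounds each term separately otherwise. For small $\epsilon$ the right-hand side is integrable against $|\Sigma|$. Hence (i) gives $\sum_{k\le n}\mu(p_k)\zeta^k=o(\tau^n)$, and all the coefficients vanish.
\end{proof}

\section{Expansion of the Dirichlet kernel along an envelope}\label{s:kernel}

In this section we consider \emph{sequences} of parameters $1\le s_0<T$, $b\in\R$ and $J\in\{0,1,\dots\}$, with $T\to\infty$. The index is suppressed, and $o(1)$ refers to this limit. We write $r=s/T$ and $\delta=\frac1{100}$. We use two types of envelope $\overline Y$, each with a tilt $\eta$.
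\begin{itemize}
\item[(I)] Here $\epsilon\in(0,\frac14]$ is fixed, $s_0\ge C_\epsilon(J+1)^{10}$, $\eta=0$, and
\[
\overline Y(s)=\begin{cases}b-(J+\frac32-\epsilon)\ln r,&r\le1,\\ b-(J+\epsilon)\ln r,&r\ge1.\end{cases}
\]
The constant $C_\epsilon\geq1$ depends only on $\epsilon$ and $\alpha$, and is fixed in Step 3 below.
\item[(II)] Here $T^{1/20}\lesssim N\lesssim T^{2/3}$, $J=\lfloor N\rfloor-1$, $\eta=N/T$, and
\[
\overline Y(s)=b-N\phi(r),\qquad \phi(r)=20\,(r^{1/20}-1).
\]
\end{itemize}
In both cases we set
\[
\sigma=y-b+\eta(s-T),\qquad E=\exp\Big(-\frac{\eta(y-b)}{2d}-\frac{\eta^2(s-T)}{4d}\Big)=\exp\Big(-\frac{\eta\sigma}{2d}+\frac{\eta^2(s-T)}{4d}\Big).
\]
With $\theta_0=\delta\sqrt{|d|/10}$, we also define
\[
h_j(T,z)=\frac2{\pi d}\int_0^{\theta_0}\sin\Big(\frac{\theta z}{\sqrt d}\Big)\,\theta^{2j+1}e^{-T\theta^2}\dd\theta .
\]
For fixed $j$, expanding the sine gives, uniformly in $z\ge0$,
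\begin{equation}\label{hasym}
h_j(T,z)=\frac{\Gamma(j+\frac32)}{\pi d^{3/2}}\,z\,T^{-j-\frac32}+O\big(T^{-j-\frac52}e^{\delta z}\big).
\end{equation}

\begin{proposition}\label{p:kernel}
Let $\overline Y$ be of type {\rm(I)} or {\rm(II)}. Assume that $|\Sigma(s,y)|\le C_0\,\cE(\overline Y(s),y)$ for $s\ge s_0$, with $C_0$ fixed. Set
\[
I(z)=\int_{s_0}^T\!\!\int_\R G(T-s,z,\sigma)\,E\,\Sigma\dd y\dd s,\qquad \mu_j^*=\int_{s_0}^\infty\!\!\int_\R\m_j(s,\sigma)\,E\,\Sigma\dd y\dd s .
\]
Then, uniformly in $z\ge0$,
\[
e^{-b}\Big|I(z)-\sum_{j<J}h_j(T,z)\,\mu^*_j\Big|\le C+o(1)\,e^{\delta z},
\]
where $C$ depends only on $C_0$ and $\alpha$. If $J=0$, the hypothesis is needed only for $s\le T$.
\end{proposition}

\begin{proof}[{\bf Proof of Proposition \ref{p:kernel}}]
\noindent{\bf \# Step 1. The expansion.}
In \eqref{G}, replace the half-line by the segment $\xi=\theta/\sqrt d$, $0\le\theta\le\theta_0$, followed by the short circular arc back to the positive axis and by the rest of that axis. On the last two pieces, $|\Im\xi|\le\delta$ and $\Re(d\xi^2)\ge c(1+|\xi|^2)$. By \eqref{mj}, for $s\le T-1$,
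\begin{equation}\label{exp}
G(T-s,z,\sigma)=\sum_{j\ge0}h_j(T,z)\,\m_j(s,\sigma)+O\big(e^{-c(T-s)+\delta z+\delta|\sigma|}\big).
\end{equation}
Since $|\sin(\theta z/\sqrt d)|\le C\theta e^{\delta z}$ on the segment,
\begin{equation}\label{hb}
|h_j|\le Ce^{\delta z}\,\Gamma(j+\tfrac32)\,T^{-j-\frac32}\qquad\text{and}\qquad |h_j|\le Ce^{\delta z}\min(\theta_0^2,j/T)^j .
\end{equation}
Let $\rho_j=\sqrt{j/(|d|s)}$. The explicit formula in \eqref{mj} gives $|\m_j|\le\frac{s^j}{j!}|\sigma|e^{\rho_j|\sigma|}$, so that
\begin{equation}\label{reg}
|h_j\m_j|\le Ce^{\delta z}\,T^{-\frac32}\sqrt{j+1}\;r^j\,|\sigma|\,e^{\rho_j|\sigma|}.
\end{equation}
We use this bound when $\rho_j\le\delta$, and we then call the index $j$ \emph{regular} at time $s$.

If $\rho_j>\delta$, Cauchy's estimate on $|\xi|=\delta$ in \eqref{mj} gives $|\m_j|\le C\big(e/(|d|\delta^2)\big)^je^{\delta|\sigma|}$. Hence $|h_j\m_j|\le Ce^{\delta z+\delta|\sigma|}\min(e/10,Cj/T)^j$. Since $j^n\le n^ne^j$ and $e^2<10$, we get, for every integer $n\ge1$,
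\begin{equation}\label{irr}
\sum_{j\ge n,\ \rho_j>\delta}|h_j\m_j|\le e^{\delta z+\delta|\sigma|}\,(Cn/T)^n .
\end{equation}

\medskip
\noindent{\bf \# Step 2. The splitting.}
Fix $L\ge1$. We write $I-\sum_{j<J}h_j\mu_j^*=I_1+I_2+I_3+I_4-I_5$, where each term is the integral against $E\Sigma$ of the following kernel.
\begin{itemize}
\item[$I_1$:] the kernel $G$, on $T-L\le s\le T$;
\item[$I_2$:] the remainder in \eqref{exp}, on $s\le T-L$;
\item[$I_3$:] the irregular terms with $j\ge J$, on $s\le T-L$;
\item[$I_4$:] the regular terms with $j\ge J$, on $s\le T-L$;
\item[$I_5$:] the terms with $j<J$, on $s\ge T-L$. These are regular for large $T$.
\end{itemize}
On $[T-L,T]$ we have $\overline Y=b+o(1)$ and $\eta L=o(1)$, so $|E\Sigma|\le Ce^be^{-|\sigma|/4}$ for large $T$. By \eqref{Gb}, $e^{-b}|I_1|\le C$, with $C$ depending only on $C_0$ and $\alpha$. Since $L$ is arbitrary, it remains to show that
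\begin{equation}\label{goal}
\|I_k\|:=\sup_{z\ge0}e^{-b-\delta z}|I_k(z)|\le C L^{-1/2}+o(1),\qquad k=2,\dots,5,
\end{equation}
with $C$ independent of $L$.

Let $Z=\overline Y(s)-b+\eta(s-T)$. For $0\le\rho\le\delta$,
\begin{equation}\label{mrho}
m_\rho(s):=e^{-b}\int_\R\langle\sigma\rangle e^{\rho|\sigma|}|E\Sigma|\dd y\le Ce^{\overline Y(s)-b}\,\langle Z\rangle\,e^{(\rho+\eta)|Z|}\,e^{\eta^2(s-T)/4}.
\end{equation}
We check below that, in both cases,
\begin{equation}\label{crude}
m_\delta(s)\le Cr^{-2J-3}\qquad\text{for }s\le T .
\end{equation}
By convexity, $\ln(T/s)\le(T-s)\frac{\ln T}{T-1}$ on $[1,T]$. As $(J+1)\ln T=o(T)$, we obtain $m_\delta(s)\le Ce^{c(T-s)/2}$, and hence \eqref{goal} for $I_2$. We shall also use the elementary bound
\begin{equation}\label{geo}
\sum_{j\ge J}\sqrt{j+1}\;r^{(j-J)/2}\le C\Big(\frac{\sqrt{J+1}}{1-r}+\frac1{(1-r)^{3/2}}\Big),\qquad 0<r<1 .
\end{equation}

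\medskip
\noindent{\bf \# Step 3. Envelopes of type (I).}
Choose $C_\epsilon$ so large that, for all $s\ge s_0$ and $j\ge0$,
\[
(J+2)\rho_j\le\tfrac\epsilon2\big(1+(j-J)_+\big),\qquad\text{and}\qquad \rho_j>\delta\ \Longrightarrow\ j\ge3J+9 .
\]
Note that $J+1\le T^{1/10}$. Put $P(r)=1+(J+2)|\ln r|$. Then \eqref{mrho} reads
\[
m_\rho(s)\le CP(r)\,r^{-(J+\frac32-\epsilon)(1+\rho)}\quad(r\le1),\qquad m_\rho(s)\le CP(r)\,r^{-(J+\epsilon)(1-\rho)}\quad(r\ge1),
\]
which implies \eqref{crude}. By \eqref{irr} with $n=3J+9$,
\[
\|I_3\|\le CT^{2J+4}(Cn/T)^n\le CT^{2J+4-5n/6}\to0 .
\]
For regular $j\ge J$ and $r\le1$, we have $r^jm_{\rho_j}\le CP(r)\,r^{(j-J)/2}\,r^{-(3-\epsilon)/2}$. We use \eqref{reg} and \eqref{geo}, and split the integral at $s=T/2$. This gives
\[
\|I_4\|\le C(J+1)^{\frac32}s_0^{-\frac38}\,T^{-\frac\epsilon2}\ln T+C(J+1)^{\frac32}\,T^{-\frac12}\ln T+CL^{-\frac12}=CL^{-\frac12}+o(1).
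\]
For $j<J$ and $s\ge T-L$, we have $r^jm_{\rho_j}\le CP(r)\,r^{-1-\epsilon/2}$. Hence $\|I_5\|\le C(J+1)^{5/2}T^{-1/2}\to0$.

\medskip
\noindent{\bf \# Step 4. Envelopes of type (II).}
Put $g(r)=\phi(r)-\ln r\ge0$. Then
\[
e^{\overline Y-b}=r^{-N}e^{-Ng},\qquad 0\le Z=N\big(r-1-\phi(r)\big)\le N(r-1-\ln r).
\]
For $r\le1$ we have $r-1-\ln r\le20\,g(r)$, as one sees by comparing second derivatives with respect to $\ln r$. We also have $g(r)\ge\ln\frac1r-20$ and $N-J<2$. Therefore \eqref{mrho} gives
\[
m_\delta(s)\le Cr^{-N}e^{-Ng/2}\le Cr^{-J}\qquad(r\le1).
\]
This proves \eqref{crude}. With \eqref{reg} and \eqref{geo}, it also yields $\|I_4\|\le CL^{-1/2}+C\sqrt{N/T}\,\ln T$. Next, $\overline Y-b$ and $Z$ are at most $20N$ for $r\le1$, so $m_\delta\le e^{CN}$ there. By \eqref{irr} with $n=J$, $\|I_3\|\le Te^{CN}(CN/T)^J\to0$.

We split $I_5$ at $s=r_*T$, where $r_*\geq2$ is a constant to be chosen. Let first $s\ge r_*T$. We apply Cauchy's estimate in \eqref{mj} on the circle $|\xi|^2=N/(|d|s)$, on which
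\[
|\xi\sigma|\le\delta|y-b|+\tfrac14\eta^2(s-T)+N/|d| .
\]
Together with the first formula for $E$ and the second bound in \eqref{hb}, this gives, for $j<J$,
\[
|h_j\m_jE|\le e^{\delta z}\sqrt s\;e^{CN}r^{N}e^{2\delta|y-b|},\qquad\text{while}\quad e^{-b}\int_\R e^{2\delta|y-b|}|\Sigma|\dd y\le Ce^{-N\phi(r)/2}.
\]
Here $C$ does not depend on $r_*$. Fix $r_*$ so that $e^{C}r^{3}e^{-\phi(r)/2}\le1$ for $r\ge r_*$. This part of $\|I_5\|$ is then at most $CNT^{3/2}2^{-N}$, which tends to $0$.

Now let $T-L\le s\le r_*T$. There $g(r)\ge c(r-1)^2$, so $Z\le CNg$. Also $\rho_j+\eta=o(1)$ uniformly in $j<J$, and
\[
\tfrac14\eta^2|s-T|=\frac{N^2|r-1|}{4T}\le\tfrac14Ng+\frac{CN^3}{T^2}\le\tfrac14Ng+C .
\]
Hence $m_{\rho_j}\le Cr^{-N}$. By \eqref{reg}, this part of $\|I_5\|$ is at most
\[
CT^{-\frac12}\sum_{j<J}\frac{\sqrt{j+1}}{N-j-1}\le C\sqrt{N/T}\,\ln N\to0 .
\]
This proves \eqref{goal}.
\end{proof}

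\begin{corollary}\label{c:edge}
Consider a sequence of admissible pairs with the same constant $C_0$, such that $Y\le\overline Y+C_0$ on $[s_0,\infty)$. If $J=0$, this is required only on $[s_0,T]$. In case {\rm(I)} with $J\ge1$, assume also that $\nu\ge J+\frac12$. Then, for each fixed $t\le0$ with $T+t>s_0$, and uniformly in $z\ge0$,
\begin{equation}\label{edge2}
e^{-b}\big|w(T+t,b+z)-\cM\big|\le C+o(1)\,e^{z/4},
\end{equation}
where $C$ does not depend on $t$. Here $\cM=h_{J-1}(T+t,z)\,\mu(\m_{J-1})$ in case {\rm(I)} with $J\ge1$ and $\nu=J+\frac12$, and $\cM=0$ in all other cases.
\end{corollary}

\begin{proof}[{\bf Proof of Corollary \ref{c:edge}}]
Replacing $T$ by $T+t$, and $N$ by $N(1+t/T)^{1/20}$, changes $\overline Y$ by $o(1)$, uniformly in $s$. We may thus take $t=0$. Completing the square gives
\[
K(T-s,\,b\pm z-y)=e^{\pm\eta z/(2d)}\,K(T-s,\pm z-\sigma)\,E ,
\]
so that, by Duhamel's formula,
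\[
w(T,b+z)=e^{\eta z/(2d)}I(z)+e^{\eta z/d}\,w(T,b-z).
\]
The last term has modulus at most $C_0e^b$, and $|e^{\eta z/(2d)}|\le1+o(1)e^{\delta z}$. By Proposition \ref{p:kernel}, it only remains to compute $\mu_j^*$.

In case (I), $\m_j(s,y-b)$ is caloric of degree $2j+1$, and differs from $\m_j(s,y)$ by a caloric polynomial of lower degree. By Lemma \ref{l:null}(ii), $\mu_j^*=0$ for $j<J-1$, and $\mu^*_{J-1}=\mu(\m_{J-1})$. The latter vanishes if $\nu>J+\frac12$.

In case (II), $E\,e^{ds\xi^2\mp i\xi\sigma}$ equals $e^{ds\zeta^2-i\zeta y}$ with $\zeta=\pm\xi-\frac{i\eta}{2d}$, up to a factor independent of $(s,y)$. The point $-\frac{i\eta}{2d}$ lies in $-\cC$ and has imaginary part $-\frac\eta2$. By Lemma \ref{l:null}(i), $\iint e^{ds\xi^2}\sin(\xi\sigma)E\Sigma=0$ for all small complex $\xi$. Expanding in $\xi$ gives $\mu_j^*=0$ for every $j$.
\end{proof}

\section{The front position: proof of Theorem \ref{t:position}}\label{s:position}

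We first convert Theorem \ref{t:liouville}(i) into a statement about touching times.

\begin{lemma}\label{l:peak}
There is no sequence of admissible pairs, with the same $C_0$, and of times $T$ with $T-s_1\to\infty$, such that \eqref{edge2} holds for every fixed $t\le0$ with $b=Y(T)$ and $\cM=0$.
\end{lemma}

\begin{proof}[{\bf Proof of Lemma \ref{l:peak}}]
The functions $v(t,z)=e^{-b}w(T+t,b+z)$ solve \eqref{weq} for $t\ge s_1-T$, and satisfy $|v|\le C_0e^z$. By parabolic estimates, a subsequence converges locally uniformly to a solution in $(-\infty,0]\times\R$. The limit is bounded by \eqref{edge2}, and therefore vanishes by Theorem \ref{t:liouville}(i). Moreover, $e^{-z/2}|v(0,z)|\le Ce^{-|z|/4}$ along the sequence. Hence $\sup_ze^{-z/2}|v(0,z)|\to0$. But this supremum equals $1$ by \eqref{Y}.
\end{proof}

\begin{proposition}\label{p:finite}
If $u_0\in\cS\setminus\{0\}$, then $\nu<\infty$.
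\end{proposition}

\begin{proof}[{\bf Proof of Proposition \ref{p:finite}}]
Assume that $\nu=\infty$. In this proof, $Y(t)$ refers to the solution started at time $0$.

\medskip
\noindent{\bf \# Step 1. We have $Y(t)\le C-ct^{1/10}$.}
For an integer $J$, let $s_0=C_{1/4}(J+1)^{10}$. The function $(1+t/s_0)^{J+1}e^{Y(t)}$ tends to $0$, so it attains its maximum over $t\geq0$ at some $t_J$. Start the solution at time $s_0$, and set $T=s_0+t_J$ and $b=Y(t_J)$. The front then lies below $b-(J+1)\ln r$, and hence below the envelope (I) with $\epsilon=\frac14$.

By Corollary \ref{c:edge} and Lemma \ref{l:peak}, $t_J$ stays bounded as $J\to\infty$. So do the maxima, since $J/s_0\to0$. Thus $e^{Y(t)}\le C2^{-J}$ whenever $t\ge C_{1/4}(J+1)^{10}$, which is the claim.

\medskip
\noindent{\bf \# Step 2. We have $Y(t)\le C-ct^{2/3}$.}
Let $s_0$ be large. By Step 1, the function $Y(t)+s_0^{2/3}\phi(1+t/s_0)$ attains its maximum over $t\geq0$ at some $t_*$. Start the solution at time $s_0$, and set
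\[
T=s_0+t_*,\qquad b=Y(t_*),\qquad N=s_0^{2/3}(T/s_0)^{1/20}\in[T^{1/20},T^{2/3}].
\]
Since $s_0^{2/3}\big(\phi(s/s_0)-\phi(T/s_0)\big)=N\phi(r)$, the front lies below the envelope (II). As before, $t_*$ stays bounded as $s_0\to\infty$. So do the maxima, because $s_0^{2/3}\phi(1+t_*/s_0)\le t_*s_0^{-1/3}$. Taking $t=s_0$ gives $Y(s_0)\le C-\phi(2)s_0^{2/3}$.

\medskip
\noindent{\bf \# Step 3. $F$ vanishes in $\cC$ near the origin.}
From now on $s_0=0$. By Step 2 and \eqref{Sighat}, there is $c>0$ such that $|\hat\Sigma(s,\zeta)|\le Ce^{-2cs^{2/3}}$ for $|\Im\zeta|\le\frac14$. For large $T$, the function
\[
F_T(\zeta)=\int_0^Te^{ds\zeta^2}\hat\Sigma(s,\zeta)\dd s
\]
is therefore holomorphic and bounded by $C$ in the disc $|\zeta|\le\varrho:=\sqrt c\,T^{-1/6}$. In the parts of $\pm\cC$ inside this disc, $|F-F_T|\le Ce^{-cT^{2/3}}$.

Since $F=0$ in $-\cC$, we have $|F_T|\le Ce^{-cT^{2/3}}$ on a quarter of the circle $|\zeta|=\varrho$. The two-constants theorem gives $|F_T|\le Ce^{-c'T^{2/3}}$ for $|\zeta|\le\varrho/2$. Choosing $T$ so that $\varrho=2|\zeta|$, we find
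\[
|F(\zeta)|\le C\exp(-c''|\zeta|^{-4})\qquad\text{for small }\zeta\in\cC .
\]
As a function of $\omega=-1/(d\zeta^2)$, $F$ is thus holomorphic in a right half-plane and bounded there by $Ce^{-c|\omega|^2}$, for some $c>0$. By the Phragm\'en--Lindel\"of principle it vanishes identically.

\medskip
\noindent{\bf \# Step 4. Conclusion.}
Let $M_n=\sup_{t\ge0}\|e^{ny}w(t)\|_2$. We have $M_0<\infty$. Assume that $M_n<\infty$. By \eqref{Sb} and the bound $|S|\le Ce^{Y}e^{-y}|w|$,
\[
\int_0^\infty\|S\|_2\dd s<\infty,\qquad \int_0^\infty\|e^{(n+1)y}S\|_2\dd s\le C_1M_n,
\]
where $C_1$ does not depend on $n$. Hence $\hat w_0(\zeta)-\int_0^\infty e^{ds\zeta^2}\hat S(s,\zeta)\dd s$ is holomorphic in the convex set $\cC\cap\{\Im\zeta<n+1\}$. It coincides with $F$ near the origin, so it vanishes in this set. For such $\zeta$,
\[
\hat w(t,\zeta)=\int_t^\infty e^{d(s-t)\zeta^2}\hat S(s,\zeta)\dd s .
\]
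At the other points of the strip $0<\Im\zeta<n+1$ we have $\Re(d\zeta^2)\ge0$, and we use the forward Duhamel formula. In both cases,
\[
|\hat w(t,\zeta)|\le|\hat w_0(\zeta)|+\int_0^\infty|\hat S(s,\zeta)|\dd s .
\]
Take $L^2$ norms on the line $\Im\zeta=a$, apply Plancherel's theorem, and let $a\uparrow n+1$. This gives
\[
M_{n+1}\le\|e^{(n+1)y}w_0\|_2+C_1M_n .
\]
Since $w_0$ vanishes on a right half-line, we deduce that $M_n\le C_2^{\,n+1}$ for all $n$ and some $C_2$. Therefore $w(t,y)=0$ for all $t$ and all $y>\ln C_2$. By analyticity $u\equiv0$ for $t>0$, which contradicts Lemma \ref{l:apriori}.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{t:position}}]
Let $J$ be the smallest nonnegative integer larger than $\nu-\frac32$. If $J\ge1$, then $\nu\ge J+\frac12$. Choose $\epsilon\in(0,\frac14]$ with $\nu+2\epsilon\le J+\frac32$, and start the solution at time $s_0=C_\epsilon(J+1)^{10}$.

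\medskip
\noindent{\bf \# Step 1. Touching times.}
Let $\psi(\tau)=Y(e^\tau)+\nu\tau$ for $\tau\ge\ln s_0$, so that $\limsup_{\tau\to\infty}\psi(\tau)/\tau=0$. Choose $\tau_k\to\infty$ with $\psi(\tau_k)/\tau_k\to0$. If $\psi$ is unbounded above, we can and do require also that $\psi(\tau_k)\to\infty$.

Let $\tau_k^*$ maximise $\psi(\tau)-\epsilon|\tau-\tau_k|$. Then $\psi(\tau_k^*)\ge\psi(\tau_k)$. Moreover $\tau_k^*\to\infty$, for otherwise $\psi(\tau_k)\le C-\epsilon\tau_k$ along a subsequence. With $T=e^{\tau_k^*}$ and $b=Y(T)$, the triangle inequality gives
\[
Y(s)\le b-\nu\ln r+\epsilon|\ln r|\qquad\text{for all }s\ge s_0 .
\]
Thus Corollary \ref{c:edge} applies with the envelope (I).

\medskip
\noindent{\bf \# Step 2. Quantisation.}
By Lemma \ref{l:peak}, the term $\cM$ cannot be zero. Hence $J\ge1$, $\nu=J+\frac12$ and $\mu(\m_{J-1})\ne0$. Set $\ell=J-1$. By Lemma \ref{l:null}(ii), $\mu$ vanishes on caloric polynomials of degree at most $2\ell$. In particular $\mu_j=0$ for $j<\ell$, and $\mu(\m_\ell)$ does not depend on the starting time, so it equals $\mu_\ell$. By \eqref{hasym},
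\begin{equation}\label{main}
\cM=T^{-\nu}\big(A_\infty z+o(1)e^{z/4}\big).
\end{equation}
If $\psi$ were unbounded above, we would have $e^{-b}T^{-\nu}=e^{-\psi(\tau_k^*)}\to0$. Then \eqref{edge2} would hold with $\cM$ replaced by $0$, against Lemma \ref{l:peak}. Therefore
\begin{equation}\label{upper}
Y(s)\le C-\nu\ln s .
\end{equation}

\medskip
\noindent{\bf \# Step 3. The leading edge at all large times.}
By \eqref{upper}, Corollary \ref{c:edge} applies along every sequence $T\to\infty$, with $b=b(T-s_0)$ as defined in the theorem and a larger $C_0$. Returning to the original time and using \eqref{main}, we obtain
\begin{equation}\label{edge3}
\limsup_{T\to\infty}\Big|e^{-b(T)}w\big(T+t,b(T)+z\big)-\frac{A_\infty}{|A_\infty|}\,z\Big|\le C\qquad\text{for all }t\le0,\ z\ge0 .
\end{equation}
For $t=0$ this is \eqref{edge}. Taking $z=C+2$, we see that $|u(T,X(T)+z/\lambda_\star)|\ge e^{-z}$ for large $T$. This is the lower bound in \eqref{pos} for $\kappa\le e^{-z}$. By \eqref{upper} and $|u|\le e^{(Y-y)/2}$, we also have
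\begin{equation}\label{tail}
|u(t,X(t)+x)|\le Ce^{-\lambda_\star x/2}\qquad\text{for }t\ge1,\ x\in\R,
\end{equation}
which gives the upper bound.
\end{proof}

\section{Construction of data with a prescribed delay: proof of Theorem \ref{t:all}}\label{s:all}

For $j\le\ell(u_0)$ we have
\begin{equation}\label{muj}
\mu_j=\int_\R\m_j(0,y)\,w_0\dd y-\int_0^\infty\!\!\int_\R\m_j\,S\dd y\dd s .
\end{equation}
This quantity is odd in $u_0$. Recall also that $u(t)$ depends continuously on $u_0$ in the uniform norm.

\begin{lemma}\label{l:borsuk}
Let $\mathbb S$ be the unit sphere, for some norm, of a finite-dimensional real subspace of $\cS$ of dimension larger than $2n$. Then $\mathbb S$ contains a datum with $\ell\ge n$. If $\alpha=\beta=0$ and the data are real-valued, dimension larger than $n$ suffices.
\end{lemma}

\begin{proof}[{\bf Proof of Lemma \ref{l:borsuk}}]
By compactness, the solutions with data in $\mathbb S$ give admissible pairs with a common $C_0$, and $Y$ is bounded above uniformly. Let $\mathbb S_j=\{u_0\in\mathbb S:\ell\ge j\}$ and $s_0=C_{1/4}(j+1)^{10}$. For $u_0\in\mathbb S_j$, the function $(s_0+t)^{j+5/4}e^{Y(t)}$ attains its maximum, by \eqref{upper}.

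These maxima are bounded on $\mathbb S_j$. Otherwise the maximising times tend to infinity along a sequence of data. Corollary \ref{c:edge} then applies with the envelope (I), $J=j$, $\epsilon=\frac14$ and $\cM=0$, and contradicts Lemma \ref{l:peak}.

By \eqref{Sb}, \eqref{muj} and dominated convergence, $\mu_j$ is continuous on $\mathbb S_j$. Its zero set is $\mathbb S_{j+1}$, so by induction every $\mathbb S_j$ is closed and symmetric. Extend $\mu_j$ continuously to $\mathbb S$, and let $\tilde\mu_j$ be the odd part of the extension. By the Borsuk--Ulam theorem, $\tilde\mu_0,\dots,\tilde\mu_{n-1}$ have a common zero. It lies successively in $\mathbb S_1,\dots,\mathbb S_n$. In the real case these functions can be taken real-valued.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{t:all}}]
\noindent{\bf \# Step 1. A family of data.}
Fix $n\ge0$, let $s_0=C_{1/4}(n+2)^{10}$, and let $T_0$ be large. For a unit vector $a=(a_0,\dots,a_n)\in\C^{n+1}$, taken real if $\alpha=\beta=0$, set
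\[
V(s,y)=\sum_{j=0}^na_j\,T_0^{j+\frac32}\,\partial_y^{2j+1}K(s,y).
\]
For $s\le T_0$ we have $|V|+|V_y|\le C\langle y\rangle(T_0/s)^{n+3/2}e^{-y^2/(8s)}$. For $s_0\le s<T_0$, define
\[
Y(s)=(n+2)\ln\frac{T_0}s,\qquad w(s,y)=\chi(s-s_0)\,\chi\big(y-Y(s)\big)\,\chi(T_0^2-y)\,V(s,y).
\]
The limit $w(T_0,\cdot)$ is smooth, compactly supported, nonzero and linear in $a$. We take it as initial datum. For $s\ge T_0$, let $w$ be the corresponding solution of \eqref{weq}, and let $Y$ be given by \eqref{Y}. Since $|w(T_0,y)|\le Cy_+$, Lemma \ref{l:apriori} gives $|w|\le Ce^y$ and $Y(T_0+t)\le C(1+t)$ for $t\geq0$, uniformly in $a$ and $T_0$.

The pair $(w,Y)$ is admissible with $s_1=T_0$, and with $C_0$ independent of $a$ and $T_0$. Indeed, let $s<T_0$. The bound $|w|\le Ce^y$ holds because $y\geq Y(s)\geq0$ on the support of $w$. The source $\Sigma$ comes from the three cut-offs. The second one contributes at most $C\langle Y\rangle(T_0/s)^{n+3/2}\le Ce^{Y}$, and only where $0\le y-Y\le1$. The other two contribute at most $Ce^{Y}e^{-y}$, thanks to the Gaussian factor.

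\medskip
\noindent{\bf \# Step 2. Proof of {\rm(i)}.}
By Lemma \ref{l:borsuk}, for each $T_0$ some unit vector $a$ gives $\ell\ge n$. Suppose that $\ell\ge n+1$ along a sequence $T_0\to\infty$, so that $\nu\ge n+\frac52$.

The function $(s/T_0)^{n+2}e^{Y(s)}$ equals $1$ for $s<T_0$ and tends to $0$ at infinity. If its maxima were unbounded, the maximising times would satisfy $T-T_0\to\infty$ along a subsequence. Corollary \ref{c:edge}, with $J=n+1$, $\epsilon=\frac14$ and $\cM=0$, would then contradict Lemma \ref{l:peak}. Hence $e^{Y(s)}\le C(T_0/s)^{n+2}$, uniformly along the sequence.

For $j\le n$ we have $\mu(\m_j)=0$ by Lemma \ref{l:null}(ii). Thus, by \eqref{Sb},
\[
\int_\R\m_j(T_0,y)\,w(T_0,y)\dd y=\int_{T_0}^\infty\!\!\int_\R\m_j\,S\dd y\dd s=O(T_0^{j+1}).
\]
On the other hand,
\[
\int_0^\infty\m_j(s,y)\,\partial_y^{2k+1}K(s,y)\dd y=-\tfrac12\,\partial_y^{2k+1}\m_j(0,0)=-\tfrac12(-d)^{-j}\,\mathbf 1_{j=k}.
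\]
So the same integral equals $-\frac12(-d)^{-j}a_jT_0^{j+3/2}+O(T_0^j)$. We conclude that $a_j=O(T_0^{-1/2})$ for all $j\le n$, which contradicts $|a|=1$. Therefore $\ell=n$ when $T_0$ is large.

\medskip
\noindent{\bf \# Step 3. Proof of {\rm(ii)}.}
We claim that $e^{Y(t)}\le C(1+t)^{-5/4}$, uniformly on $\|\cdot\|$-bounded sets of nonzero data. On such a set, $M$, the upper bound for $Y$ and the constant in \eqref{Sb} are uniform.

If the claim fails, there are data and times $T\to\infty$ such that $(1+t)^{5/4}e^{Y(t)}$ attains its maximum over $[0,T]$ at $T$, with a value larger than $1$. Set $b=Y(T)$, so that $|b|\le C\ln T$. For fixed $t\le0$ and $T'=T+t$,
\[
w(T',b+z)-w(T',b-z)=\int_\R G(T',z,y-b)\,w_0\dd y-\int_0^{T'}\!\!\int_\R G(T'-s,z,y-b)\,S\dd y\dd s .
\]
By \eqref{Gb}, the first integral is $O(zT^{-3/2}\ln T)=o(e^b)\,z$. The second is covered by Proposition \ref{p:kernel} with $J=0$ and $\epsilon=\frac14$, after a fixed translation in time. Hence \eqref{edge2} holds with $\cM=0$. The proof of Lemma \ref{l:peak} uses only this estimate, the equation and the bound $|w|\le Me^y$, so it gives a contradiction. The claim follows.

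By dominated convergence, the double integral in \eqref{muj} with $j=0$ is therefore continuous along $\|\cdot\|$-bounded sequences of data that converge uniformly. In particular $\mu_0$ is continuous, and $\{\ell=0\}=\{\mu_0\ne0\}$ is open.

For density, let $\mu_0(u_0)=0$ and $\gamma>0$, and take $\varphi\in C_c(\R)$ with $\int\varphi=1$. Let $u_0^k$ correspond to $w_0+\frac\gamma k\varphi(\cdot-k)$. Then $\|u_0^k-u_0\|\le C\gamma$, and $u_0^k\to u_0$ uniformly as $k\to\infty$. By \eqref{muj}, $\mu_0(u_0^k)\to\gamma\ne0$.
\end{proof}

\section{Rigidity and convergence: proofs of Theorems \ref{t:liouville} and \ref{t:conv}}\label{s:rigid}

Both parts of Theorem \ref{t:liouville} follow from a linear statement.

\begin{lemma}\label{l:liouville}
Let $v_t=dv_{yy}-R$ in $(-\infty,0]\times\R$, where
\[
|v|\le C\min(1,e^y),\qquad |R|\le Ce^{-|y|},\qquad \Re(\bar vR)\ge0 .
\]
Then $v\equiv0$.
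\end{lemma}

\begin{proof}[{\bf Proof of Lemma \ref{l:liouville}}]
By parabolic estimates, $|v_y|\le C\min(1,e^y)$. For small $\gamma>0$, set
\[
H_0(t)=\|e^{-\gamma y}v(t)\|_2,\qquad H_1(t)=\|e^{-\gamma y}v_y(t)\|_2,\qquad H=\sup_{t\le0}H_0(t)<\infty .
\]
For functions of time we use the norm
\[
[f]=\sup_{t\le0}\Big(\gamma^2\int_{t-\gamma^{-2}}^t|f|^2\Big)^{1/2},
\]
which does not increase under $f\mapsto f(\cdot-\tau)$ for $\tau\ge0$. The sign condition gives
\[
(H_0^2)'+(\Re d)\,H_1^2\le C\gamma^2H_0^2,\qquad\text{and hence}\qquad [H_1]\le C\gamma H,\quad H\le C[H_0].
\]
Let $\Lambda=2\ln(1/\gamma)$. Integrating $v_y$ from $-\Lambda$, we get $|v(t,y)|\le C\gamma^2+C\sqrt\Lambda\,H_1(t)$ for $|y|\le\Lambda$. For these $y$,
\begin{equation}\label{trace}
[v(\cdot,y)]\le C\gamma^2+C\sqrt\Lambda\,\gamma H .
\end{equation}

Now solve the equation in $\{y>\Lambda\}$ from time $t-\tau_0$, and let $\tau_0\to\infty$. The initial term disappears, because $v$ is bounded and $\|G(\tau_0,z,\cdot)\|_1\to0$. For $z>0$ we obtain
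\[
v(t,\Lambda+z)=-2d\int_0^\infty K_y(\tau,z)\,v(t-\tau,\Lambda)\dd\tau-\int_0^\infty\!\!\int_0^\infty G(\tau,z,\sigma)\,R(t-\tau,\Lambda+\sigma)\dd\sigma\dd\tau .
\]
By \eqref{Gb}, the last term is $O(\gamma^2)$. By \eqref{Gb} again and Minkowski's inequality, \eqref{trace} extends to all $y\ge-\Lambda$. Since $|v|\le Ce^y$ for $y\le-\Lambda$,
\[
H^2\le C\int_\R e^{-2\gamma y}\,[v(\cdot,y)]^2\dd y\le C\gamma^3+C\gamma\Lambda H^2 .
\]
Hence $H\to0$ as $\gamma\to0$, and $v\equiv0$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{t:liouville}}]
Under the hypotheses, $|S|\le C\min(e^y,\langle y\rangle^3e^{-2y})\le Ce^{-|y|}$. For (i), apply Lemma \ref{l:liouville} to $v=w$ and $R=S$, noting that $\Re(\bar wS)=e^{-2y}|w|^4$.

For (ii), apply it to the difference of two solutions. The sign condition holds because $f(w)=(1+i\beta)|w|^2w$ is monotone when $|\beta|\le\sqrt3$, a known fact \cite{OY}. Indeed, its real differential satisfies
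\[
\Re\big(\bar h\,\mathrm Df(w)h\big)=2|w|^2|h|^2+\Re\big((1+i\beta)w^2\bar h^2\big)\ge\big(2-\sqrt{1+\beta^2}\big)|w|^2|h|^2\ge0 .\qedhere
\]
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{t:conv}}]
\noindent{\bf \# Step 1. Existence, uniqueness and convergence.}
Let $u_0\in\cS\setminus\{0\}$. The functions
\[
(t,z)\mapsto e^{-i\arg A_\infty}e^{-b(T)}\,w\big(T+t,b(T)+z\big)
\]
solve \eqref{weq} and are bounded by $Me^z$. They are thus precompact, as $T\to\infty$, for locally uniform convergence in $(-\infty,0]\times\R$. By \eqref{edge3}, every limit satisfies the hypotheses of Theorem \ref{t:liouville} with $A=1$, and so do its backward translates in time. Hence there is only one limit, and it is a function $W(z)$ that depends neither on $t$ nor on $u_0$.

Set $Q(x)=e^{-(1-i\alpha)\lambda_\star x}W(\lambda_\star x)$. Its uniqueness follows from Theorem \ref{t:liouville}(ii). By \eqref{var}, the convergence in \eqref{conv} holds on compact sets, and \eqref{tail} extends it to $[-R,\infty)$.

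\medskip
\noindent{\bf \# Step 2. Monotonicity of $|Q|$.}
Suppose that $e^{-y}|W|$ takes the same value at two points $y_1\ne y_2$. Choose $\varphi_1,\varphi_2$ so that the stationary solutions $W_k=e^{i\varphi_k-y_k}W(\cdot+y_k)$ agree at $0$. Their difference $v$ satisfies $|v|+|v'|\le Ce^y$ and $dv''=e^{-2y}\big(f(W_1)-f(W_2)\big)$. Multiply by $\bar v$, integrate over $(-\infty,0)$ and take real parts. The monotonicity of $f$ gives
\[
(\Re d)\int_{-\infty}^0|v'|^2\dd y\le0 .
\]
So $v=0$ on $(-\infty,0]$, and then on $\R$ by uniqueness for the ODE. Thus $|Q|$ is periodic, which is impossible since $Q\not\equiv0$ and $Q(+\infty)=0$. Hence $|Q|$ is injective, and therefore strictly decreasing. Let $\varrho=|Q|(-\infty)>0$.

\medskip
\noindent{\bf \# Step 3. The wake.}
Let $y_k\to-\infty$, and let $\widetilde W$ be a $C^2_{\rm loc}$ limit of $e^{-y_k}W(\cdot+y_k)$. Then $|\widetilde W|=\varrho e^y$, so $\widetilde W'/\widetilde W=1+i\vartheta(y)$ with $\vartheta$ real. The equation becomes
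\[
i\vartheta'+(1+i\vartheta)^2=(1+i\beta)(1-i\alpha)\varrho^2 .
\]
Its real part shows that $\vartheta$ is constant. Comparing arguments then gives
\[
\vartheta=\tan\tfrac12(\arctan\beta-\arctan\alpha),
\]
independently of the sequence. Hence $Q'/Q\to i\lambda_\star(\alpha+\vartheta)$ as $x\to-\infty$, and the addition formulas give $\lambda_\star(\alpha+\vartheta)=q_\star$. Finally, $\widetilde W$ corresponds to a plane wave of \eqref{cgl} with wavenumber $q_\star$, whose amplitude satisfies $\varrho^2=1-q_\star^2$. This proves \eqref{wake}.
\end{proof}

\appendix

\section{A priori bounds}\label{s:app}

\begin{proof}[{\bf Proof of Lemma \ref{l:apriori}}]
With $\rho(x)=1/\cosh(x-x_0)$, integration by parts and Young's inequality give
\[
\frac{\mathrm d}{\mathrm dt}\int\rho|u|^2\le C\int\rho|u|^2-2\int\rho|u|^4\le C-\int\rho|u|^2 .
\]
So $\int_{x_0}^{x_0+1}|u|^2$ is bounded uniformly in $t$ and $x_0$, and $\int_{x_0}^{x_0+1}|u|^3\le C\|u\|_\infty$. For $\tau\le\min(1,t)$, Duhamel's formula then gives
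\[
\|u(t)\|_\infty\le C\tau^{-1/2}+C\sqrt\tau\sup_{t-\tau\le s\le t}\|u(s)\|_\infty .
\]
If $\tau=t$, the first term can be replaced by $C\|u_0\|_\infty$. Fixing a small upper bound for $\tau$ yields global existence and the bound $M$.

Consequently $w$ solves a linear heat equation with a potential bounded by $CM^2$. Duhamel's formula and Gr\"onwall's lemma give the weighted bounds, as well as $\|w(t+1)\|_\infty\le C\|w(t)\|_2$. The norm $\|w(t)\|_2$ is nonincreasing, because $\Re d>0$ and $\Re(\bar wS)\ge0$.

Bounded solutions of strongly parabolic semilinear systems with constant coefficients and polynomial nonlinearities are real analytic in space and time for $t>0$ \cite{TBDHT}. This applies to the system satisfied by $(\Re u,\Im u)$. If $u(t_0,\cdot)\equiv0$, then $u=0$ for $t\ge t_0$, hence for all $t>0$, and so $u_0=0$.
\end{proof}

\end{document}
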